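# Mastermind: the leading constant and the number of rounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Martinsson and Su showed that black-peg Mastermind with $n$ positions and $n$ colours can be solved with $O(n)$ queries. We show that $O(n)$ queries suffice even if they must be asked in $O(\log\log n)$ rounds, and that this number of rounds is optimal. We also raise the deterministic lower bound from about $n$ to $(3-o(1))n$, and give polynomial-time strategies using $9.5n$ queries (deterministic) and $6.5n$ queries (randomized).

For $k$ colours, we show that the randomized complexity is $(2+o(1))\,n\log k/\log n+\Theta(k)$. We determine the deterministic and randomized complexities up to a factor $1+o(1)$ whenever $k/n\to0$ or $k/n\to\infty$. The case $k=2$ settles the leading constant for adaptive coin weighing.

## 1. Introduction

A codeword $X\in[k]^n$ is hidden. A query $q\in[k]^n$ is answered by the number of positions where $q$ agrees with $X$. The game ends when $X$ itself is queried.

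Let $D(n,k)$ be the least worst-case number of queries of a deterministic strategy. Let $R(n,k)$ be the least worst-case expected number of queries of a randomized strategy. A *round* is a batch of queries chosen before any of their answers is seen. The final guess is not counted as a round.

We write $\log=\log_2$. Asymptotic notation refers to $n\to\infty$, uniformly in $k\ge2$. Put
$$\Phi=\Phi(n,k)=\frac{2n\log k}{\log n},\qquad \Lambda=\lceil\log n\rceil .$$

### Previous results

For $k=n$, Chvátal [2] gave a strategy with $O(n\log n)$ queries. Doerr, Doerr, Spöhel and Thomas [3] improved this to $O(n\log\log n)$, and showed that a single round requires $\Theta(n\log n)$ queries.

Martinsson and Su [8] gave a randomized polynomial-time strategy with $O(n)$ queries, and deduced that $R(n,k)=\Theta(\Phi+k)$. Their proof is not optimized and gives a bound between about $20n$ and $39n$, depending on $n$. Martinsson [7] proved that also $D(n,k)=\Theta(\Phi+k)$. For $k=n$, I know of no earlier lower bound with leading term above $n$, and no earlier result on how many rounds a linear number of queries requires.

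Sharp constants were known for *one-round* strategies with *fixed* $k$. There the optimal number of queries is $(1+o(1))\Phi$. For $k=2$, which is coin weighing with a spring scale, this is due to Erdős and Rényi [4], Lindström [6], and Cantor and Mills [1]. For every fixed $k$ it is due to Jiang and Polyanskii [5]. For adaptive strategies a gap of a factor 2 remained even when $k=2$. Both [7] and [8] single this out as an open problem.

### New results

**Theorem 1 ($n$ colours).**

(a) There is a constant $c_0>0$ such that, for large $n$,
$$(3-o(1))n\le D(n,n)\le 9.5n,\qquad (2+c_0)n\le R(n,n)\le 6.5n .$$

(b) Let $2\le G\le\log n$ be an integer. There is a randomized strategy that finds the codeword with probability $1-o(1)$ using $O(Gn)$ queries in $O(\log\log n/\log G)$ rounds. Every randomized strategy that uses $O(Gn)$ queries and succeeds with probability at least $1/2$ needs $\Omega(\log\log n/\log G)$ rounds.

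The strategies in (a) and (b) run in polynomial time.

In particular, $\Theta(\log\log n)$ rounds are necessary and sufficient for a linear number of queries.

**Theorem 2 (any number of colours).** There are constants $c_0,C_0>0$ such that
$$(1-o(1))\Phi+c_0k\ \le\ R(n,k)\ \le\ (1+o(1))\Phi+C_0k,$$
$$(1-o(1))(\Phi+k)\ \le\ D(n,k)\ \le\ (1+o(1))\Phi+k+C_0\sqrt{nk}.$$
If $k/n\to0$, both $R$ and $D$ equal $(2+o(1))\,n\log k/\log n$. If $k/n\to\infty$, both equal $(1+o(1))k$.

**Corollary 3.** The optimal number of adaptive spring-scale weighings that identify the counterfeit coins among $n$ coins is $(2+o(1))n/\log n$, with or without randomization.

The exact constants for $k=\Theta(n)$ remain open.

### Methods and credit

The strategies build on the idea of [8], developed further in [7]: run binary searches for all colours, and merge their queries by the Cantor–Mills recursion. The new ingredients are a packing lemma that attains the optimal rate even when colours repeat (Section 3), and a pipeline that keeps all levels of the search busy (Section 4).

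The lower bounds use the entropy method, which Pippenger [10] applied to one-round coin weighing. We combine it with standard martingale properties of posterior probabilities.

## 2. The factor two

Entropies are in nats. For an integer-valued random variable $A$, a real $\mu$ and $b>0$,
$$H(A)\le \frac{\mathbb E(A-\mu)^2}{b}+\ln\bigl(1+\sqrt{\pi b}\bigr),\tag{1}$$
$$H(A)\le \frac{\mathbb E|A-\mu|}{b}+\ln(1+2b).\tag{2}$$
Both follow from Gibbs' inequality $H(A)\le\mathbb Ef(A)+\ln\sum_{z\in\mathbb Z}e^{-f(z)}$. Here we use that the sum of a nonnegative unimodal function over $\mathbb Z$ is at most its maximum plus its integral.

A *cell* is a pair (position, colour). It is *true* if the codeword has that colour at that position, so exactly $n$ cells are true. A query is a set of cells, and its answer is the number of true cells in it. In this section we allow any set of at most $n$ cells as a query.

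**Proposition 4.** Suppose the entries of $X$ are independent, each uniform on some set of $k$ colours. Every deterministic strategy that identifies $X$ uses at least $(1-o(1))\Phi(n,k)$ queries in expectation.

*Proof.* Let $\tau$ be the expected number of queries. Let $Q_t$ be the $t$-th query and $A_t$ its answer, with $Q_t=\emptyset$ after the strategy stops. Let $p_t(z)$ be the probability that cell $z$ is true, given the first $t$ answers. This is a martingale in $t$.

Since $A_t$ is known at time $t$, we have $A_t=\sum_{z\in Q_t}p_t(z)$. The number $\mu_t=\sum_{z\in Q_t}p_{t-1}(z)$ is known at time $t-1$. By Cauchy–Schwarz and the orthogonality of martingale increments,
$$\sum_t\mathbb E(A_t-\mu_t)^2\le n\sum_z\sum_t\mathbb E\bigl(p_t(z)-p_{t-1}(z)\bigr)^2\le n\sum_z\Pr(z\text{ is true})=n^2 .$$

Apply (1), conditionally on the past, to each query that is actually made. The answers determine $X$, so the chain rule gives
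$$n\ln k\le n^2/b+\tau\ln\bigl(1+\sqrt{\pi b}\bigr).$$
Taking $b=n\ln n$ proves the claim. ∎

Fixing the random choices of a randomized strategy and averaging gives
$$R(n,k)\ge(1-o(1))\Phi.\tag{3}$$
A weighing is a query of the permitted kind with $k=2$. So Proposition 4 and the constructions of [1, 6] prove Corollary 3.

**Proposition 5.** $D(n,k)\ge(1-o(1))(\Phi+k)$, and $R(n,k)\ge kn/(n+1)$.

*Proof.* If $k\le\sqrt n$, then $k=o(\Phi)$ and the first bound follows from (3). Otherwise put $k'=\lceil k/\log n\rceil$ and answer 0 to the first $k-k'$ queries. Each position still has at least $k'$ untried colours, and every codeword made of untried colours is consistent with the answers. By Proposition 4, some such codeword needs $(1-o(1))\Phi(n,k')=(1-o(1))\Phi(n,k)$ further queries.

For the second bound, fix a deterministic strategy. Let $t_j$ be the first time at which position $j$ is guessed correctly. The vector $(t_1,\dots,t_n)$ determines the whole play, by induction on time: query $t$ is correct at $j$ exactly when $t\ge t_j$ and it agrees with query $t_j$ at $j$.

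Hence at most $t^n$ codewords are solved within $t$ queries. For a uniform codeword, the expected number of queries is at least $\int_0^k(1-(t/k)^n)\,dt=kn/(n+1)$. ∎

In particular, $D(n,n)\ge(3-o(1))n$.

## 3. Packing many questions into one round

**Lemma 6.** For every $m\ge1$ there are an even number $a=a(m)\le2m$, an $a\times a$ matrix $W$ with entries in $\{0,\pm1\}$, and a set $I\subseteq[a]$ of size $a/2$, with the following property. For $z\in\mathbb Z^a$ and $y\in\{0,\dots,m\}^I$, the vector
$$Wz+\sum_{i\in I}y_ie_i$$
determines both $z$ and $y$. Construction and decoding take time polynomial in $m$ and the input length. Moreover, $a(2)=4$.

*Proof.* For $m=1$ take $p=a=2$ and $W=\begin{pmatrix}1&1\\1&-1\end{pmatrix}$. For $m\ge2$ take a prime $p$ with $m<p<2m$, put $a=p+1$, and let $W$ be Paley's conference matrix of order $a$ [9]. In both cases $W$ has entries in $\{0,\pm1\}$ and $WW^{\mathsf T}=p\cdot\mathrm{Id}$.

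The group $\mathbb Z^a/W\mathbb Z^a$ therefore has order $p^{a/2}$ and is annihilated by $p$. So it is an $\mathbb F_p$-vector space of dimension $a/2$. Choose $I$ so that the unit vectors $e_i$, $i\in I$, form a basis of it. The given vector then determines each $y_i$ modulo $p$. This gives $y$, and inverting $W$ gives $z$. ∎

**Lemma 7.** One round of $O(n/\log n)$ queries finds a wrong colour for every position.

*Proof.* It suffices to find all the values $y_j=1+\mathbf 1[X_j=1]-\mathbf 1[X_j=2]\in\{0,1,2\}$. Ask the all-2 query. Then the query with colour 1 on $S$ and colour 2 elsewhere gives $\sum_{j\in S}y_j$. So any sum of the $y_j$ with coefficients in $\{0,\pm1\}$ costs two queries.

Suppose $N$ such sums determine $U$ ternary unknowns. Take four disjoint copies of this system. For each $g\in[N]$, apply Lemma 6 with $m=2$ to the $g$-th sums of the four copies and two new unknowns. The resulting $4N$ sums determine $4U+2N$ unknowns. Starting from $N=1$ and $U=0$, we find that $4^t$ sums determine $t4^t/2$ unknowns. ∎

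From now on we may leave positions of a query *blank*, by writing a wrong colour there.

A *probe* is a triple $(c,S,B)$, where $c$ is a colour, $S\subseteq B\subseteq[n]$, and the number $m\ge1$ of occurrences of $c$ in $B$ is already known. We use the following terms.

- The *value* $y$ of the probe is the number of occurrences of $c$ in $S$.
- Its *multiplicity* is $m$, and its *weight* is $\log(2m)$.
- It is *light* if $m\le\Lambda^2$, and *heavy* otherwise.
- A *job* is a list of probes with the same set $B$, called the job's *block*.

Note that
$$1\le\log(2m)\le\min(m,\,2\sqrt m).\tag{4}$$

Writing $c$ on $S$ contributes $y$ to the answer of a query. Writing $c$ on $B\setminus S$ contributes $m-y$. So if some jobs have disjoint blocks, one query evaluates any signed sum of values that contains at most one probe from each job.

**Lemma 8 (packing).** Fix $\eta>0$, and let $\sqrt n\le T\le n^2$. Consider a sequence of jobs of light probes with pairwise disjoint blocks. Let $N_j$ be the number of probes in job $j$, and let $C_j$ be the total weight of the jobs before it. Suppose that
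$$2(N_j+\Lambda^8)\,4^{C_j/T}\le(1-\eta)T\qquad\text{for all }j.\tag{5}$$
Then, for large $n$, all values can be found in polynomial time from one round of $(1+o(1))T$ queries.

*Proof.* Put $K=\Lambda^4$ and $L=\lceil T/K\rceil$.

*Frames.* A *frame* is a rooted tree whose nodes have *spans*. The root has span 1. Each internal node has a *type* $m\le\Lambda^2$. An internal node of type $m$ and span $w$ has $a=a(m)$ children, each of span $aw$. It also has
$$\kappa=\frac a2\Bigl\lfloor \frac{L}{aw}\Bigr\rfloor$$
*slots*. A slot holds a probe of multiplicity $m$, or is empty and has value 0.

We claim that if each job has probes in at most one node of a frame, then $L$ queries determine all values in that frame.

To each node of span $w$ we assign $\lfloor L/w\rfloor$ linear forms in the values. The forms of a leaf are zero. At an internal node, divide the slots into groups of $a/2$. For each $g\le\lfloor L/(aw)\rfloor$, let $z$ consist of the $g$-th forms of the $a$ children, and let $y$ consist of the values in the $g$-th group. Give the node the $a$ coordinates of $Wz+\sum_{i\in I}y_ie_i$ as forms. Set any remaining forms to zero.

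By induction, each form is a signed sum containing at most one probe from each node of the subtree. So each of the $L$ forms of the root costs one query. Applying Lemma 6 from the root downwards recovers all values. This proves the claim.

It remains to place all probes in $K+2\Lambda^2$ frames, since $(K+2\Lambda^2)L=(1+o(1))T$.

*Placement.* Initially each frame is a single leaf. Call an internal node *open* if it has an empty slot, and *full* otherwise. Process the jobs in order. At the start of a job, mark exactly those frames that contain an open node. Place each probe, of multiplicity $m$ say, as follows.

1. If there is an open node of type $m$, put the probe there.
2. Otherwise *visit* an unmarked frame and mark it. Let $w$ be the least span of its leaves. If $w\le L/(2\Lambda^4)$, turn such a leaf into an internal node of type $m$ and put the probe there. If not, repeat this step.

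At all times there is at most one open node of each type, and the open nodes lie in distinct frames. Each job uses at most one node in each frame. We must show that step 2 never runs out of unmarked frames.

Since $a\le2\Lambda^2$ and $L/(2w)\ge\Lambda^4$, every internal node satisfies
$$\kappa\ge \frac L{2w}-\Lambda^2\ge(1-\Lambda^{-2})\frac L{2w}.\tag{6}$$

*A potential.* The leaves of a frame satisfy $\sum 1/w=1$. Define the potential of the frame as $\Psi=\sum_{\text{leaves}}(\log w)/w$. Then some leaf has $w\le2^{\Psi}$. Turning a leaf of span $w$ into an internal node increases $\Psi$ by $(\log a)/w$.

For a node that is now full, (6) shows that this increase is at most $2/((1-\Lambda^{-2})L)$ times the total weight of its probes. For each of the at most $\Lambda^2$ open nodes, it is at most $\log(2\Lambda^2)$. So at the start of job $j$,
$$\frac1K\sum_{\text{frames}}\Psi\le\frac{2C_j}{(1-\Lambda^{-2})T}+\frac{\Lambda^2\log(2\Lambda^2)}{K}=\frac{2C_j}{T}+o(1).\tag{7}$$
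The last step uses $C_j/T\le\Lambda$, which follows from (5).

Suppose job $j$ runs out of frames. At most $\Lambda^2$ frames were marked at its start, and at most $\Lambda^2$ frames now contain an open node. So it has visited $K$ frames in which it either created no node or filled the node it created.

Each of these frames received at least $(L/2)2^{-\Psi}-\Lambda^4$ probes of job $j$, where $\Psi$ is its potential at the start of the job. If a node was created, this follows from (6). Otherwise the expression is negative. By convexity and (7),
$$N_j\ge\frac{KL}2\,2^{-2C_j/T-o(1)}-\Lambda^8 .$$
Since $KL\ge T$, this contradicts (5). ∎

Even when (5) fails, the procedure is safe to run. It either reports that it has run out of frames, or finds the correct values with the stated number of queries.

## 4. The pipeline

The *blocks of depth $d$* are the sets
$$\{x\in[n]:\ j\le(x-1)2^d/n<j+1\},\qquad 0\le j<2^d .$$
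Each is the union of two blocks of depth $d+1$. Any $q$ consecutive blocks of depth $d$ contain at most $qn2^{-d}+1$ positions. The *census* of a block lists how often each colour occurs in it. Blocks of depth $\Lambda$ have at most one position, so their censuses determine $X$.

A pipeline has the following parameters:

- depths $d_0<\dots<d_h=\Lambda$;
- a partition of the colours into $\ell$ classes, numbered $0,\dots,\ell-1$, of sizes as equal as possible;
- a speed $v>0$ and a round length $T$;
- positive integers $b_0,\dots,b_{h-1}$.

Put
$$s_i=n2^{-d_i},\qquad P=\frac n{\ell v},\qquad u_i=\frac{s_i}{\ell v},\qquad t_i=\sum_{j<i}(b_ju_j+T).$$

Before the pipeline starts, we apply Lemma 7 and find the censuses at depth $d_0$. The latter takes at most $2^{d_0}k$ queries.

For $0\le i<h$, *stage $i$* has one job for each colour class $g$ and each block $j$ of depth $d_i$. This job has number $q=g2^{d_i}+j$. Its probes are computed from the counts of the class-$g$ colours in its block. Their values must determine the counts of these colours in its sub-blocks of depth $d_{i+1}$. We specify the probes in Section 5.

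**Lemma 9 (pipeline).** Fix $\eta>0$, and let $n/\Lambda^3\le T\le n^2$. Let $\rho_i,\nu_i\ge0$ and put $Y_i=4^{\rho_0+\dots+\rho_i}$. Suppose the following hold for the given codeword and all $i<h$.

- **(P1)** For every $q$, any $q$ consecutive jobs of stage $i$ have total weight at most $qu_i\rho_i+n^{2/3}$.
- **(P2)** Each job of stage $i$ has at most $b_iu_i\nu_i+\Lambda^2$ probes.
- **(P3)** $2\nu_iY_i\le1-\eta$, and $Y_i,b_i\le n/\Lambda^{12}$.
- **(P4)** Either $\ell=1$ or $t_h+u_0\le P$.

Then, for large $n$, all jobs can be completed in at most $(n/v+t_h)/T$ rounds. The number of queries is at most $(1+o(1))(n/v+t_h)$ plus the number of heavy probes.

*Proof.* Give job $q$ of stage $i$ the time window
$$[\,t_i+qu_i,\ t_i+(q+b_i)u_i\,).$$
The rounds correspond to the intervals $[rT,(r+1)T)$ for $r=0,1,\dots$. For each $m\le\Lambda^2$, place the job's probes of multiplicity $m$ at equally spaced times in its window. Each is evaluated in the round containing its time. Ask the heavy probes individually, in the first round that meets the window.

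*The schedule is consistent.* Consider two distinct jobs with intersecting blocks.

Suppose they have the same colour class. Then one is job $q$ of a stage $i$, and the other is job $q'$ of a stage $i'>i$, on a sub-block. Here $q'u_{i'}\ge qu_i$ and $t_{i'}\ge t_i+b_iu_i+T$. So the second window starts at least $T$ after the first ends. In particular, the probes of each job are known before they are needed.

For different classes, fix a common position $x$ and put $\xi=(x-1)/n$. Every job of class $g$ whose block contains $x$ has its window inside
$$[\,(g+\xi)P-u_0,\ (g+\xi)P+t_h-T\,).$$
By (P4), these intervals are at least $T$ apart for different $g$.

Thus the jobs that meet any one round have disjoint blocks. The last display also shows that all windows end by time $n/v+t_h-T$, which bounds the number of rounds.

*Each round can be packed.* Fix a round and a stage $i$. Let $f_q$ be the fraction of the window of job $q$ that lies in the round, and let $\omega_q$ be the weight of that job. Every time lies in at most $b_i$ windows of the stage. Hence $\sum_qf_q\le T/u_i$, and at most $2b_i$ jobs have $0<f_q<1$.

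The sequence $f_q$ is unimodal, so each set $\{q:f_q>y\}$ consists of consecutive jobs. By (P1),
$$\sum_qf_q\omega_q=\int_0^1\sum_{q:\,f_q>y}\omega_q\,dy\le\rho_iT+n^{2/3}.$$

For a job with $0<f_q<1$, rounding adds at most one probe of each multiplicity. That is at most $\Lambda^2$ probes, of total weight at most $\Lambda^3$. So the light probes of stage $i$ in this round weigh at most
$$\rho_iT+n^{2/3}+2b_i\Lambda^3=\rho_iT+o(T/\Lambda).$$
Also $f_q\le\min(1,T/(b_iu_i))$. By (P2), each job of stage $i$ has at most $\nu_iT+2\Lambda^2$ light probes in the round.

Order the jobs of the round by stage. For a job of stage $i$, the left side of (5) is at most
$$2(\nu_iT+2\Lambda^2+\Lambda^8)(1+o(1))Y_i\le(1-\eta+o(1))T,$$
by (P3). So Lemma 8 applies with $\eta/2$. ∎

## 5. The strategies

A randomized strategy may assume that $X$ is uniform, by applying an independent random cyclic shift to the colour names at each position. All the constructions below take time polynomial in $n$ and $k$.

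### 5.1 Halving

In Sections 5.1–5.3 we take $d_i=d_0+i$ and $T=n/\Lambda^3$. A job has one probe for each colour of its class that occurs in its block, and $S$ is the left child of the block. Each stage has at most $n/\Lambda^2$ heavy probes, so there are at most $n/\Lambda$ in total.

The *load* of a job is the sum of the multiplicities of its probes. We need the following property.

**(E)** For all $i$ and $q$, any $q$ consecutive jobs of stage $i$ have total load at most $qs_i/\ell+n^{2/3}$. Each single job has load at most $1.001s_i/\ell+\Lambda^2$.

Our deterministic strategies take $\ell=1$. The load is then the size of the block, so (E) always holds.

Our randomized strategies take $\ell=\Lambda$, and are used only when $k\ge\sqrt n$. Each position has a colour in a given class independently, with probability at most $1/\ell+1/k$. By Hoeffding's inequality, with probability $1-o(1)$ the count of every class in every interval exceeds its mean by at most $n^{0.6}$. Consecutive jobs cover at most $\ell$ such intervals, which gives the first part of (E). By Chernoff's bound, the second part fails for a given job with probability $e^{-\Omega(\Lambda^2)}$, and there are $O(n\Lambda)$ jobs. So (E) holds with probability $1-o(1)$.

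If a randomized strategy runs out of frames, it switches to the deterministic strategy of Section 5.2. For $k\le n$, this adds $o(n)$ to the expected number of queries.

### 5.2 The upper bounds in Theorem 1(a)

Take
$$v=0.249,\qquad \rho_i=v,\qquad b_i=\lceil2^{(i-1)/2}\rceil,\qquad \nu_i=1.001v/b_i .$$
By (4), the weight of a job and its number of probes are both at most its load. So (E) gives (P1) and (P2). Since $Y_i\le2^{(i+1)/2}$, we have $2\nu_iY_i\le4.004v<0.997$. Also $Y_i,b_i=O(\sqrt n)$, so (P3) holds.

In the sum $\sum_ib_i2^{-i}$, the odd indices contribute at most 1, and the indices 0 and 2 contribute $3/2$. For even $i\ge4$ we have $b_i\le3\cdot2^{(i-4)/2}$, so these indices contribute at most $3/8$. Hence
$$t_h\le\tfrac{23}8\,2^{-d_0}P+n/\Lambda^2 .$$

*Deterministic strategy.* Take $\ell=1$ and $d_0=3$. Find the census of $[n]$ with $k$ monochromatic queries. Perform the first three halvings by asking each probe individually, which takes at most $3n$ queries. For every $k$ and large $n$, we get
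$$D(n,k)\le k+3n+\Bigl(1+\frac{23}{64}\Bigr)\frac n{0.249}+o(n)\le k+8.5n.\tag{8}$$

*Randomized strategy for $k=n$.* Take $\ell=\Lambda$ and $d_0=2$. Then $t_h+u_0\le(31/32+o(1))P$, so (P4) holds. Perform the first two halvings individually. They cost one query for each colour present in each block, so their expected costs are $(1-e^{-1}+o(1))n$ and $2(1-e^{-1/2}+o(1))n$. Therefore
$$R(n,n)\le\Bigl(1+(1-e^{-1})+2(1-e^{-1/2})+\frac1{0.249}+o(1)\Bigr)n<6.5n .$$

### 5.3 The upper bounds in Theorem 2

Let $\alpha\le1/4$ be a small constant, chosen below. If $k>\alpha n$, both upper bounds follow from (8). Assume from now on that $k\le\alpha n$.

Take $\rho_i=v\gamma_i$, where $\gamma_i=\min(1,3\sqrt{k/s_i})$. When $\gamma_i=1$, (P1) follows from (E) as before. When $\gamma_i<1$, we use that a job has at most $2k/\ell$ probes, and that by (4)
$$\log(2m)\le m\sqrt{k/s_i}+\sqrt{s_i/k}.$$
Together with (E), this bounds the weight of $q$ consecutive jobs by $3q\sqrt{ks_i}/\ell+n^{2/3}$, which is (P1).

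The stages with $s_i>9k$ contribute less than 4 to $\sum\gamma_i$, by a geometric series. At most four stages have $k<s_i\le9k$. Hence $\gamma_0+\dots+\gamma_i\le9+\log\max(1,k/s_i)$. Since $s_i>1$ for $i<h$,
$$Y_i\le\bigl(512\max(1,k/s_i)\bigr)^{2v}\le(512k)^{2v}.\tag{9}$$

Take
$$\nu_i=\frac1{4Y_i},\qquad b_i=\Bigl\lceil \frac{8v\min(k,s_i)Y_i}{s_i}\Bigr\rceil .$$
A job has at most $2\min(k,s_i)/\ell+\Lambda^2$ probes, so (P2) holds. Condition (P3) holds whenever $v\le\Lambda$ and $(512k)^{2v}\le n/\Lambda^{14}$, which will be true in both cases below. Finally,
$$\ell t_h\le\frac{2s_0}v+8Z+\frac n\Lambda,\qquad\text{where } Z=\sum_{i<h}\min(k,s_i)Y_i.\tag{10}$$

**Case I: $512k\le n/\Lambda^{14}$.** Define $v$ by $(512k)^{2v}=n/\Lambda^{14}$, so that $1/2\le v\le\Lambda$. By (9), each term of $Z$ is at most $n/\Lambda^{14}$.

Take $\ell=1$ and $d_0=\lceil\frac12\log(n/k)\rceil$. Both $2^{d_0}k$ and $s_0$ are $O(\sqrt{nk})$, which here is $o(n/\Lambda)$. Thus
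$$D(n,k)\le(1+o(1))\frac nv+O\Bigl(\frac n\Lambda\Bigr)=\Bigl(1+o(1)+O\Bigl(\frac1{\log k}\Bigr)\Bigr)\Phi .$$
For each fixed $k$, the theorem of Jiang and Polyanskii [5] quoted in Section 1 gives $D(n,k)\le(1+o(1))\Phi$. Use their bound for $k$ below an arbitrarily large constant, and ours above it. This gives $R\le D\le(1+o(1))\Phi$, uniformly in Case I.

**Case II: $n/(512\Lambda^{14})<k\le\alpha n$.** Here $\Phi=(2+o(1))n$. Take $v=(1-\varepsilon)/2$ with $\Lambda^{-1/2}\le\varepsilon\le1/2$. Then $n/v\le2n(1+2\varepsilon)$, and $(512k)^{2v}\le512n^{1-\varepsilon}\le n/\Lambda^{14}$ for large $n$.

By (9), a term of $Z$ is at most $512k$ if $s_i>k$, and at most $512k(s_i/k)^\varepsilon$ otherwise. So
$$Z=O\bigl(k\log(n/k)+k/\varepsilon\bigr).$$

For the deterministic strategy, take $\ell$ and $d_0$ as in Case I, and $\varepsilon=\max(\sqrt{k/n},\Lambda^{-1/2})$. By (10), the total number of queries is at most $(2+o(1))n+O(\sqrt{nk})$.

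For the randomized strategy, take $\ell=\Lambda$, $d_0=2$ and $\varepsilon=\max(C_1k/n,\Lambda^{-1/2})$. Choose the constant $C_1$ large, and then $\alpha$ small, so that $\varepsilon\le1/2$ and $8Z+n/\Lambda\le n/2$. By (10),
$$\ell(t_h+u_0)\le\frac{3n}{4v}+\frac n2\le\frac nv,$$
so (P4) holds. In particular $t_h=o(n)$. The expected number of queries is at most $4k+n/v+o(n)=(2+o(1))n+O(k)$.

### 5.4 The upper bound in Theorem 1(b)

Let $k=n$ and let $X$ be uniform. Take $\ell=1$ and $d_i=\min(G^i-1,\Lambda)$, stopping at the first index $h$ with $d_h=\Lambda$. Then $h=O(\log\log n/\log G)$. Since $d_0=0$, the preparations take one round of $O(n)$ queries.

*The jobs.* A job of stage $i$ must descend $\delta=d_{i+1}-d_i\le\min(G^{i+1},\Lambda)$ levels at once. We use power sums, as in the decoding of BCH codes. Label the sub-blocks $1,\dots,2^\delta$. For a colour that occurs $m\ge1$ times in the block, choose a prime $p$ with $m2^\delta<p\le2m2^\delta$.

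For each $j\in[m]$ and each of the $\lceil\log p\rceil$ binary digits, make one probe. Its set $S$ is the union of the sub-blocks whose label $x$ is such that this digit of $x^j\bmod p$ equals 1.

The values give the first $m$ power sums, modulo $p$, of the labels of the $m$ occurrences. Since $p>m$, Newton's identities give the monic polynomial over $\mathbb F_p$ with these labels as roots. Since $p>2^\delta$, this determines the multiset of labels.

We have $\lceil\log p\rceil\le\delta+m\le2m\delta$. So the colour needs at most $2m^2\delta$ probes, of total weight at most $2m^3\delta$.

*Multiplicities.* With probability at least $1-n/\Lambda!=1-o(1)$, no colour occurs more than $\Lambda$ times in $X$. In that case there are no heavy probes.

The number $m$ of occurrences of a colour in a block is binomial with mean $\mu\le1$, so $\mathbb Em^3\le\mu+3\mu^2+\mu^3\le5\mu$. Consider the sum of $\min(m,\Lambda)^3$ over all colours and over $q$ consecutive blocks of depth $d_i$. Its mean is at most $5(qs_i+1)$, and changing one entry of $X$ changes it by $O(\Lambda^2)$. By McDiarmid's inequality, with probability $1-o(1)$ none of these polynomially many sums exceeds its mean by more than $n^{0.6}$.

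On these two events, (P1) holds with $\rho_i=10vG^{i+1}$.

*Parameters.* Take $v=1/(160G)$. For $i<h$ we get $\rho_0+\dots+\rho_i\le G^i/8=(d_i+1)/8$, so $Y_i\le2^{(d_i+1)/4}$.

If $s_i\ge n^{2/3}$, then by (P1) a job has at most $11G(d_i+1)s_i$ probes. Otherwise $d_i>\frac13\log n$, and a job has at most $2\Lambda^2(s_i+1)$ probes. In both cases the number is $O(2^{d_i/4}u_i)$. So (P2) and (P3) hold with $\nu_i=1/(4Y_i)$ and $b_i=\lceil C_22^{d_i/2}\rceil$, for a large constant $C_2$.

Finally, take $T=P/h$, where $P=160Gn$. Then $t_h=P+\sum_ib_i2^{-d_i}P=O(P)$. Lemma 9 gives $O(Gn)$ queries in $O(h)$ rounds.

The strategy gives up if some colour occurs more than $\Lambda$ times, or if it runs out of frames. This happens with probability $o(1)$.

## 6. The remaining lower bounds

Fix a deterministic strategy and let $X$ be uniform. For the analysis only, we insert *tests* between the answers. A test reveals whether one cell is true, and no cell is tested twice. The strategy does not see the results.

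The *posterior* of a cell is its probability of being true, given all answers and tests so far. A test of a cell with posterior $p$ has conditional entropy at most $p\ln(e/p)$. The expected sum of $p$ over a sequence of tests equals the expected number of true cells that these tests find.

### 6.1 Rounds

**Proposition 10.** Let $k=n$ and $G\ge1$. Suppose a strategy uses at most $Gn$ queries in $r$ rounds, and then outputs $X$ with probability at least $1/2$. Then $(100G)^r>\ln(n/4)$.

*Proof.* By averaging, we may assume that the strategy is deterministic and $X$ is uniform. Put $M=100G$ and $\theta_t=\exp(M^t)/n$. Suppose for a contradiction that $\theta_r\le1/4$.

After round $t$, repeatedly test an untested cell with posterior at least $\theta_t$, until none remains. Initially all posteriors are $1/n<\theta_0$. Let $\tau_t$ be the expected number of queries in round $t$. Let $F_t$ be the expected number of true cells found by the tests after round $t$.

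Condition on the history at the start of round $t$. Each answer in that round is a known number plus a nonnegative variable of mean at most $n\theta_{t-1}$. By (2) with $b=n\theta_{t-1}$, its entropy is at most $1+\ln3+M^{t-1}\le4M^{t-1}$. The tests after round $t$ have total conditional entropy at most $F_t\ln(e/\theta_t)=F_t(\ln n-M^t+1)$.

The history up to the end of these tests is a function of $X$, and each true cell found fixes one entry of $X$. So the entropy of this history is
$$n\ln n-H(X\mid\text{history})\ge(F_1+\dots+F_t)\ln n .$$
Comparing this with the upper bound from the chain rule gives
$$\sum_{i\le t}F_i(M^i-1)\le4\sum_{i\le t}M^{i-1}\tau_i .$$
Hence $F_t\le8\sum_{i\le t}M^{i-1-t}\tau_i$. Summing over $t$ gives $\sum_tF_t\le8Gn/(M-1)<n/4$.

So with probability at least $3/4$, some position has no true cell found. Every cell at that position has final posterior below $1/4$. The output is therefore correct with probability at most $\frac14+\frac34\cdot\frac14<\frac12$, a contradiction. ∎

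This completes the proof of Theorem 1(b).

### 6.2 The constant exceeds two when $k=\Theta(n)$

The idea is that answers can have large variance only if true cells are queried many times. Since a query holds only $n$ cells, few cells can be queried many times.

**Proposition 11.** There is an absolute constant $c_0>0$ with the following property. For every fixed $\beta>0$, all sufficiently large $n$, and $\beta n\le k\le10n$, we have $R(n,k)\ge2n+c_0k$.

*Proof.* Let $\tau$ be the expected number of queries of a deterministic strategy on a uniform codeword. Taking $c_0\le1/10$, we may assume $\tau\le3n$. All implied constants below are absolute.

*Choosing a scale.* Let $S_j$ be the expected number of cells that appear in at least $2^j$ queries. Then $\sum_{j\ge0}2^jS_j\le2n\tau\le6n^2$. Put
$$U_d=\sum_{j=0}^d2^{-(d-j)/4}\,2^jS_j,$$
so that $\sum_dU_d=O(n^2)$.

Let $J$ be a positive integer, bounded in terms of $\beta$ and chosen below. Pick $d\in[J]$ with $U_d=O(n^2/J)$, and put $\theta=J2^d/n$. Then $\theta<1$ for large $n$, and
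$$\theta S_d\le\theta2^{-d}U_d=O(n).\tag{11}$$

Before each answer is revealed, perform two kinds of tests. First, test each untested cell that makes its $2^d$-th appearance in the current query. Second, repeatedly test an untested cell with posterior at least $\theta$, until none remains.

*Entropy of the tests.* The expected numbers of tests of the two kinds are at most $S_d$ and $n/\theta$. The expected sum of the tested posteriors is at most $n$. We have $p\ln(e/p)\le p\ln(1/\theta)+\theta$ for every $p$. So by (11), the tests have total conditional entropy at most
$$n\ln(1/\theta)+O(n).\tag{12}$$

*Deviation of the answers.* For a cell in a query, let $p$ and $p'$ be its posteriors just before and just after the answer. As in Proposition 4, the answer minus its conditional mean is the sum of $p'-p$ over the cells of the query. Only untested cells contribute. These have $p<\theta$, and have appeared fewer than $2^d$ times.

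Let $V$ be the expected sum of $|p'-p|$ over all queries and all their untested cells. We claim that
$$V=O(2^{d/2}n).\tag{13}$$

For $z\ge0$ put $g(z)=1+\frac34(z-1)-z^{3/4}$. This function is positive except at $z=1$, has $g''(1)>0$, and grows linearly. So $\min(|z-1|,(z-1)^2)\le Cg(z)$ for an absolute constant $C$. It follows that
$$|z-1|\le1/\sigma+C\sigma g(z)\qquad\text{for all }\sigma\ge1 .$$

Put $\varphi(p)=\theta^{1/4}p^{3/4}$, so that $p\le\varphi(p)$ when $p\le\theta$. Take $z=p'/p$, multiply by $p$, and take the expectation given the past. Since $\mathbb Ep'=p$,
$$\mathbb E|p'-p|\le p/\sigma+C\sigma\bigl(\varphi(p)-\mathbb E\varphi(p')\bigr).\tag{14}$$
This also holds when $p=0$.

Fix $0\le j<d$. Apply (14) with $\sigma=2^{j/2}$ to the appearances numbered $2^j,\dots,2^{j+1}-1$ of each cell, as long as the cell is untested. True cells make at most $2^jn$ such appearances. So the terms $p/\sigma$ contribute at most $2^{j/2}n$ in expectation.

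For the other terms, note that $\varphi$ of a cell's posterior is a nonnegative supermartingale. Its conditional expected drop is nonnegative at every step, including at tests. From any stopping time onwards, these drops sum in expectation to at most its value at that time.

So the other terms contribute at most $C2^{j/2}\,\mathbb E\sum\varphi(p^*)$. This sum runs over the cells that make a $2^j$-th appearance, and $p^*$ is the posterior just before the corresponding answer. The expected number of terms is $S_j$, and $\mathbb E\sum p^*\le n$.

Put $\lambda=2^{(d-j)/4}$. By the weighted AM–GM inequality, $\varphi(p)\le\lambda p+\theta\lambda^{-3}$. The total contribution of this $j$ to $V$ is therefore at most a constant times
$$2^{j/2}\bigl(\lambda n+\theta\lambda^{-3}S_j\bigr)=2^{d/2}\lambda^{-1}\bigl(n+\theta2^{-d}\,2^jS_j\bigr).$$
Summing over $j<d$ and using (11) proves (13).

*Conclusion.* Apply (2) to each answer, with $\mu$ its conditional mean and $b=2^{d/2}$. By (13), the answers have total conditional entropy at most $\frac12\tau d\ln2+O(n)$. Adding (12) gives
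$$n\ln k\le n\ln\frac n{J2^d}+\frac{\tau d\ln2}2+C_3n,$$
for an absolute constant $C_3$. Equivalently,
$$(\tau-2n)\,\frac{d\ln2}2\ge n\Bigl(\ln\frac{Jk}n-C_3\Bigr).$$

Choose $J=\lceil e^{C_3+1}n/k\rceil$, so that the right side is at least $n$. Since $d\le J\le(e^{C_3+1}+10)n/k$, we obtain
$$\tau-2n\ge \frac{2n}J\ge \frac{2k}{e^{C_3+1}+10}.\qquad∎$$

Taking $k=n$ completes the proof of Theorem 1(a).

### 6.3 Completing Theorem 2

The upper bounds were proved in Section 5.3, and the deterministic lower bound in Proposition 5. For the randomized lower bound, fix $\beta>0$ and let $n$ be large.

- If $k\le\beta n$, then $k\le\beta\Phi$. To see this, use $\Phi\ge n$ when $k\ge\sqrt n$, and $\Phi\ge 2n/\log n$ otherwise. So (3) gives $R\ge(1-\beta-o(1))\Phi+k$.
- If $\beta n\le k\le10n$, then $\Phi=(2+o(1))n$, and Proposition 11 applies.
- If $k\ge10n$, then $\Phi=2n+2n\log(k/n)/\log n\le0.3k$. Proposition 5 gives $R\ge0.9k\ge\Phi+0.6k$.

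Since $\beta$ is arbitrary and $c_0$ does not depend on it, $R\ge(1-o(1))\Phi+c_0k$ uniformly in $k$.

If $k/n\to0$, then $k+\sqrt{nk}=o(\Phi)$, so $R$ and $D$ are both $(1+o(1))\Phi$. If $k/n\to\infty$, then Proposition 5 and (8) give $kn/(n+1)\le R\le D\le k+8.5n$, so both are $(1+o(1))k$. ∎

## References

1. D. G. Cantor and W. H. Mills, *Determination of a subset from certain combinatorial properties*, Canad. J. Math. 18 (1966).
2. V. Chvátal, *Mastermind*, Combinatorica 3 (1983).
3. B. Doerr, C. Doerr, R. Spöhel and H. Thomas, *Playing Mastermind with many colors*, J. ACM 63 (2016). arXiv:1207.0773.
4. P. Erdős and A. Rényi, *On two problems of information theory*, Publ. Math. Inst. Hungar. Acad. Sci. 8 (1963).
5. Z. Jiang and N. Polyanskii, *On the metric dimension of Cartesian powers of a graph*, J. Combin. Theory Ser. A 165 (2019). arXiv:1712.02723.
6. B. Lindström, *On a combinatory detection problem I*, Publ. Math. Inst. Hungar. Acad. Sci. 9 (1964).
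7. A. Martinsson, *Optimal schemes for combinatorial query problems with integer feedback*. arXiv:2203.09496.
8. A. Martinsson and P. Su, *Mastermind with a linear number of queries*, Combin. Probab. Comput. 33 (2024), 143–156. arXiv:2011.05921.
9. R. E. A. C. Paley, *On orthogonal matrices*, J. Math. Phys. 12 (1933).
10. N. Pippenger, *An information-theoretic method in combinatorial theory*, J. Combin. Theory Ser. A 23 (1977).
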